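\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.2in]{geometry}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\vp}{\varpi}
\newcommand{\Gr}{\mathcal Gr}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\rH}{\mathrm H}
\newcommand{\tH}{\widehat{\mathrm H}}
\newcommand{\pH}{{}^{\mathfrak p}\mathrm H}
\newcommand{\ptH}{{}^{\mathfrak p}\widehat{\mathrm H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
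\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}

\title{Smith theory and dual homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a number field, let $\sigma$ be an automorphism of prime order $p$, and let $H$ be the identity component of its fixed points. Treumann and Venkatesh used Smith theory to lift mod $p$ systems of Hecke eigenvalues from $H$ to $G$, and posed the problem of finding a homomorphism of dual groups in characteristic $p$ which accounts for the lift. We construct such a homomorphism for every $G$, $\sigma$ and $p$. It comes from a tensor functor between Satake categories, obtained by taking perverse cohomology of the Smith functor.
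\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $k$ be an algebraic closure of $\Fp$. Let $G$ be a connected reductive group over a number field $F$, let $\sigma$ be an $F$-automorphism of order $p$, and put $H=(G^\sigma)^\circ$. For almost every place $v$, the spherical Hecke algebras with $\Fp$-coefficients are related by the \emph{normalized Brauer homomorphism}
\[
\br_v:\cH_{G,v}\longrightarrow\cH_{H,v},\qquad f\longmapsto (f*\sigma f*\cdots*\sigma^{p-1}f)|_{H(F_v)}.
\]
Treumann and Venkatesh \cite{TV} showed that composition with the maps $\br_v$ lifts eigenvalues in the mod $p$ cohomology of arithmetic subgroups of $H$ to those of $G$. If this is an instance of Langlands functoriality, then all the $\br_v$ should be induced by one homomorphism of $L$-groups over $k$. They call such a homomorphism \emph{$\sigma$-dual}. The purpose of this paper is to show that it always exists.

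We use the form ${}^cG=\check G\rtimes\Gal(\overline F/F)$ of the $L$-group for which the Satake isomorphism needs no square roots (see \ref{satake}). Elements of $k\otimes\cH_{G,v}$ are then functions on the Frobenius coset $\check G(k)\phi_v$.

\begin{Thm}\label{main}
For all $G$, $\sigma$ and $p$ there is a homomorphism $\psi:{}^cH\to{}^cG$, defined over $\Fp$ and commuting with the projections to $\Gal(\overline F/F)$, such that for all but finitely many $v$
\[
\br_v(f)(y)=f(\psi(y))\qquad\text{for all }f\in k\otimes\cH_{G,v},\ y\in\check H(k)\phi_v.
\]
The restriction of $\psi$ to $\check H$ has finite kernel.
\end{Thm}

Under the standing hypotheses of the existence theorem of \cite{TV}, we can return to the usual $L$-groups.

\begin{Cor}\label{Lgroup}
Suppose that $p=2$, or that $G$ is simply connected and $H$ is semisimple. Then there is a $\sigma$-dual homomorphism ${}^LH\to{}^LG$.
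\end{Cor}

Two partial results were known. Treumann and Venkatesh, following Treumann's study of inner automorphisms of split groups \cite{Tr}, treat simply connected $G$ with semisimple $H$ by a case-by-case analysis. They leave open the pairs $(E_6,A_2^3)$, $(E_6,A_5A_1)$ and $(E_6,C_4)$. Feng \cite{F1,F2} gives a uniform construction using parity sheaves, under a lower bound on $p$ which excludes the bad primes. These primes are central to the problem: if $G$ is simple, $\sigma$ is inner and $H$ is semisimple, then $p$ is bad. As far as we know, the three $E_6$ cases, and the general case at small primes, were open.

\subsection{The Smith functor} Let $\vp=\la\sigma\ra$. The fixed locus of $\vp$ on the affine Grassmannian $\Gr_G$ is $\Gr_H$. Treumann's Smith functor restricts a $\vp$-equivariant sheaf to this locus and discards perfect complexes. The output lies in a $2$-periodic category, and the difficulty is to recover an honest perverse sheaf from it.

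Leslie and Lonergan \cite{LL} do this in two ways in their study of loop rotation (which was developed further in \cite{RW,AS}). The first is to lift Tate-parity sheaves to parity sheaves. This is the route followed by Feng. It requires parity sheaves to be perverse, which can fail in bad characteristic \cite{JMW}. The second, in \cite[\S7]{LL}, is to take \emph{perverse Tate cohomology} and to compute it by hyperbolic localization. We adapt the second construction to $\sigma$. Our observation is that it is a tensor functor under a parity condition on weight spaces, with no condition on stalks.

\begin{Thm}\label{tensorintro}
Let $\mathcal P$ be the category of $\vp$-equivariant spherical perverse sheaves on $\Gr_G$ whose total cohomology is a permutation module for $\vp$. Perverse Tate cohomology defines a symmetric monoidal functor $\Phi$ from $\mathcal P$ to the Satake category of $H$. The total cohomology of $\Phi\cF$ is the even Tate cohomology of the total cohomology of $\cF$.
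\end{Thm}

We apply $\Phi$ to the norm $V*\sigma V*\cdots*\sigma^{p-1}V$, which always lies in $\mathcal P$. This use of the norm, and the idea of comparing the Smith functor with fusion, are taken from \cite{F1,F2}. Tannakian duality then gives $\psi$, and a trace computation identifies its effect on Hecke algebras.

\begin{Rem}
We do not show that the Smith functor applied to $\cF$ is isomorphic to $\Phi\cF$ in the periodic category. Feng proves such a statement for large $p$ and uses it to compare Fargues--Scholze parameters. We make no claim about those parameters.
\end{Rem}

\subsection{Application to torsion classes} Suppose that $G$ is semisimple and that $G^\sigma$ is connected. The lifting theorem of \cite[\S5]{TV} says the following. If a system of eigenvalues $(\chi_v)$ occurs in the $k$-cohomology of the locally symmetric space of $H$ at some level, then $(\chi_v\circ\br_v)$ occurs for $G$ at some level. In both cases finitely many places are ignored. Theorem \ref{main} therefore gives:

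\begin{Cor}
Under these hypotheses, a mod $p$ eigenclass for $H$ with Satake parameters $y_v$ gives rise to a mod $p$ eigenclass for $G$ with Satake parameters $\psi(y_v)$ for almost all $v$.
\end{Cor}

\subsection{Outline} Section \ref{prelim} collects what we need about the Satake category. Sections \ref{point} and \ref{sheaves} treat Tate cohomology, first over a point and then for sheaves. We prove Theorem \ref{tensorintro} in Section \ref{smith}, and Theorem \ref{main} and Corollary \ref{Lgroup} in Section \ref{dual}.

\section{Preliminaries}\label{prelim}

\subsection{Notation} The prime $p$ may be $2$. Let $S$ be the spectrum of a field, or a nonempty open subscheme of the spectrum of a ring of integers, with $p$ invertible on $S$. Fix a geometric point of $S$ and let $\Pi$ be the fundamental group. From now on $G$ is a reductive group scheme over $S$ with an action of $\vp$. We assume that $H=(G^\sigma)^\circ$ is a reductive group scheme. This is automatic over a field, and holds over a ring of integers after shrinking $S$. We write $2\rho_G$ for the sum of the positive roots.

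\subsection{Conventions on sheaves} Sheaves are \'etale, constructible and have $\Fp$-coefficients. On an ind-scheme they have finite type support. For a scheme $Y$ of finite type over a connected regular base $Z$, \emph{perverse} means perverse on geometric fibres. We abbreviate ``universally locally acyclic over $Z$'' to ULA. We use the following results of \cite{HS}.
\begin{enumerate}[label=(P\arabic*)]
\item Perverse sheaves form the heart of a t-structure. Its cohomology functors $\pH^n$ commute with base change in $Z$ and preserve the ULA property.
\item Restriction of ULA perverse sheaves to the generic fibre is fully faithful, and its image is closed under subquotients. In particular, restriction over a dense open subset of $Z$ is fully faithful.
\end{enumerate}

\subsection{The Satake category}\label{satake} Let $\Sat_G$ be the category of $L^+G$-equivariant perverse sheaves on $\Gr_G$ which are ULA over $S$. An equivariant complex is ULA exactly when its cohomology sheaves are lisse along the Schubert cells. This follows by induction on the support, using Demazure resolutions. We recall three features of $\Sat_G$ from \cite{MV,Z1}.

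\emph{Weights.} On a geometric fibre choose a Borel subgroup $B=TU$, and let $Y_\nu=LU\cdot t^\nu$ for $\nu\in X_*(T)$. For $\cF\in\Sat_G$, the complex $R\Gamma_c(Y_\nu,\cF)$ is concentrated in degree $\la2\rho_G,\nu\ra$. Call its cohomology $\omega_\nu\cF$. Total cohomology $\omega$ is exact and faithful, and $\omega=\bigoplus_\nu\omega_\nu$ canonically. For an equivariant complex $\cK$ which is bounded below, it follows that
\begin{equation}\label{texact}
\rH_c^{\,n+\la2\rho_G,\nu\ra}(Y_\nu,\cK)=\omega_\nu(\pH^n\cK).
\end{equation}
The parity of $\la2\rho_G,\nu\ra$ defines a locally constant function $d_G:\Gr_G\to\mathbb Z/2$.

\emph{Fusion.} Let $X=\mathbb A^1_S$ and let $\Gr_{G,r}\to X^r$ be the Beilinson--Drinfeld Grassmannian. Given equivariant ULA complexes $\cF_1,\dots,\cF_r$, their twisted product lives on the convolution Grassmannian $\widetilde{\Gr}_{G,r}$. Its direct image under the proper map $m:\widetilde{\Gr}_{G,r}\to\Gr_{G,r}$ is the fusion product $\cF_1\circledast\cdots\circledast\cF_r$. This complex is ULA over $X^r$, and is perverse if the $\cF_j$ are. It restricts to the external product away from the diagonals, and to the convolution $\cF_1*\cdots*\cF_r$ on the small diagonal.

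By (P2), the interchange of two factors extends across the diagonal. Multiplying the result by $(-1)^{d_G(\cF_1)d_G(\cF_2)}$ gives the commutativity constraint. With this constraint, $\omega$ is a symmetric monoidal functor to vector spaces.

\emph{The dual group.} The functor $\omega$ induces an equivalence
\[
\Sat_G\simeq\Rep_{\Fp}({}^cG),\qquad {}^cG=\check G\rtimes\Pi,
\]
under which $\Rep(\Pi)$ consists of the local systems on the unit section. Here $\gamma\in\Pi$ acts on $\check G$ by the pinned action followed by conjugation by $\rho_G(\chi(\gamma))$, where $\chi$ is the character of $\Fp(-1)$.

Over a field this is \cite{MV} together with Galois descent \cite[\S5.5]{Z1}. For general $S$, (P2) identifies $\Sat_G$ with a tensor subcategory of the category for the generic fibre, closed under subquotients. Its objects are unramified. It contains $\Rep(\Pi)$, and it contains the standard sheaves on Galois-stable unions of cells, among which is a faithful representation of $\check G$. Hence it is $\Rep(\check G\rtimes\Pi)$.

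\subsection{Hecke algebras}\label{hecke} Suppose that $S=\Spec\mathbb F_q$, with geometric Frobenius $\phi$. Let $\cH_G$ be the $\Fp$-valued spherical Hecke algebra of $G(\mathbb F_q(\!(t)\!))$. An object $V\in\Sat_G$ gives the function
\[
f_V(x)=(-1)^{d_G(x)}\tr(\phi,V_x),\qquad x\in\Gr_G(\mathbb F_q).
\]
These functions span $\cH_G$, and $f_{V*V'}=f_V*f_{V'}$. The Satake isomorphism identifies $k\otimes\cH_G$ with the $\check G$-invariant regular functions on $\check G\phi$, and sends $f_V$ to the character of $V$ \cite{Z2}. For a rational Borel subgroup, the constant term
\[
\mathrm{CT}(f)(\nu)=\sum_{x\in Y_\nu(\mathbb F_q)}f(x),\qquad \nu\in X_*(T)^\phi,
\]
is injective, since it is triangular with powers of $q$ on the diagonal.

Define $\br:\cH_G\to\cH_H$ by the formula in the introduction. It is $\Fp$-linear. Indeed, the cross terms in the norm of a sum have the form $\sum_j\sigma^jh$, and such a function vanishes on $\Gr_H$.

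\section{Tate cohomology}\label{point}

Fix a generator $u$ of $\rH^2(\vp,\Fp)$. For a bounded complex $C$ of finite $\Fp[\vp]$-modules and $a\in\mathbb Z/2$, set
\[
\tH^a(C)=\colim_{n\equiv a}\rH^n(\vp,C),
\]
with transition maps given by $u$. For a module $M$ we have $\tH^0(M)=M^\vp/NM$, where $N=\sum_j\sigma^j$.

\subsection{Permutation modules} A permutation module is the sum of a trivial module and a free module. This class is closed under tensor products and direct summands.

\begin{Lem}\label{perm}
\begin{enumerate}
\item For permutation modules $M$ and $M'$, the cup product $\tH^0(M)\otimes\tH^0(M')\to\tH^0(M\otimes M')$ is an isomorphism.
\item Let $V$ be a finite-dimensional $\Fp$-vector space, and let $\sigma$ permute the factors of $V^{\otimes p}$ cyclically. Then $V^{\otimes p}$ is a permutation module. The map $v\mapsto v^{\otimes p}$ is a natural linear isomorphism $V\to\tH^0(V^{\otimes p})$, compatible with tensor products.
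\end{enumerate}
\end{Lem}

\begin{proof}
In (1), both sides vanish if either module is free, and the claim is clear for trivial modules. In (2), a basis of $V$ gives a basis of $V^{\otimes p}$ which is permuted by $\vp$, and whose fixed elements are the $p$-th powers. The map is additive because the cross terms are norms, and it is linear because $c^p=c$ in $\Fp$.
\end{proof}

\subsection{Traces} Tate cohomology does not determine traces in general, but it does in the following situation.

\begin{Lem}\label{trace}
Let $M\to C$ be a morphism in $D^b(\Fp[\vp])$ with perfect cone, where $M$ is a permutation module in degree $0$. For every endomorphism $\phi$ of $C$,
\[
\sum_j(-1)^j\tr(\phi,\rH^jC)=\tr(\phi,\tH^0(C)).
\]
\end{Lem}

We do not assume that $\phi$ acts on $M$.

\begin{proof}
Free modules are injective. So we may represent $C$ by a bounded below complex $I$ of finite free modules, and $\phi$ by a chain map. Take $n$ large and even, and let $Z=\ker(I^n\to I^{n+1})$. Then $C$ is also represented by $\cdots\to I^{n-1}\to Z$. An equivariant endomorphism of a free module has trace zero, so the left side equals $\tr(\phi,Z)$. Moreover
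\[
\rH^n(\vp,C)=Z^\vp/d(NI^{n-1})=Z^\vp/NZ.
\]
The module $Z$ is stably isomorphic to the $n$-th cosyzygy of $M$, hence to $M$ itself. Thus $Z=W\oplus P$ with $W$ trivial and $P$ free. The diagonal block of $\phi$ on $P$ has trace zero. The block on $W$ is the endomorphism induced on $Z^\vp/NZ\cong W$.
\end{proof}

\section{Perverse Tate cohomology}\label{sheaves}

Let $Y$ be of finite type over a connected regular base $Z$, and let $\vp$ act trivially on $Y$. For $\cK\in D^b_c(Y,\Fp[\vp])$ write $\cK^{h\vp}=R\Gamma(\vp,\cK)$, a complex on $Y$ which is bounded below.

\subsection{The construction} The following is a relative version of the functor of \cite[\S7]{LL}.

\begin{Def}
For $a\in\mathbb Z/2$, the \emph{perverse Tate cohomology} of $\cK$ is
\[
\ptH^a(\cK)=\colim_{n\equiv a}\pH^n(\cK^{h\vp}).
\]
\end{Def}

\begin{Lem}\label{basic}
The transition maps are isomorphisms for large $n$. The functor $\ptH^a$ commutes with base change in $Z$, and takes ULA complexes to ULA perverse sheaves.
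\end{Lem}

\begin{proof}
The complex $\cK^{h\vp}$ is the totalization of
\[
\cK\xrightarrow{1-\sigma}\cK\xrightarrow{N}\cK\xrightarrow{1-\sigma}\cdots.
\]
The class $u$ shifts the columns by two, so its cone is bounded. This proves the first claim. Any given $\pH^n$ can be computed from finitely many columns. The other claims therefore follow from (P1).
\end{proof}

\subsection{Localization} We need Smith's localization theorem in the following form; compare \cite{Tr}.

\begin{Lem}\label{loc}
Let $f:W\to Y$ be a $\vp$-invariant quasi-projective morphism. Let $W'\subset W$ be a closed stable subscheme such that $\vp$ acts freely on the complement, and let $f'=f|_{W'}$. For a bounded equivariant complex $\cK$ on $W$, the restriction map $f_!\cK\to f'_!(\cK|_{W'})$ induces an isomorphism on $\ptH^a$. If $Y$ is a geometric point, the cone of this map is perfect.
\end{Lem}

\begin{proof}
Up to shift, the cone is $f_!$ of the restriction of $\cK$ to $W\setminus W'$. This restriction descends to a bounded complex on $(W\setminus W')/\vp$. Applying $(-)^{h\vp}$ to the cone gives the direct image with proper supports of the descended complex, which is bounded. So the cone contributes nothing to $\pH^n$ for large $n$. Finally, a bounded complex of finite $\Fp[\vp]$-modules with bounded group cohomology is perfect.
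\end{proof}

\subsection{Products} External product over $Z$ is t-exact, because the coefficients form a field. The cup product $\cK_1^{h\vp}\boxtimes\cK_2^{h\vp}\to(\cK_1\boxtimes\cK_2)^{h\vp}$ commutes with $u$, so it gives maps
\begin{equation}\label{cup}
\ptH^a(\cK_1)\boxtimes\ptH^b(\cK_2)\longrightarrow\ptH^{a+b}(\cK_1\boxtimes\cK_2).
\end{equation}
These maps are associative. They commute with the interchange of factors up to the Koszul sign $(-1)^{ab}$.

\section{Smith theory and the Satake category}\label{smith}

\subsection{Fixed points} Work on a geometric fibre. Since $\sigma$ is semisimple, it preserves a pair $T\subset B=TU$ \cite[\S7]{St}. The groups $T_H=(T^\sigma)^\circ$ and $B_H=T_HU^\sigma$ form a Borel pair of $H$ \cite[\S1]{DM}. By conjugation, every Borel pair of $H$ arises in this way. We have $X_*(T_H)=X_*(T)^\sigma$. Write $Y^H_\mu$ for the semi-infinite orbits in $\Gr_H$.

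\begin{Lem}\label{fixed}
For $\mu\in X_*(T_H)$, the fixed points of $\sigma$ on $Y_\mu$ are $Y_\mu^H$. The group $\vp$ acts freely on $\Gr_G\setminus\Gr_H$.
\end{Lem}

\begin{proof}
The stabilizer of $t^\mu$ in $LU$ is pro-unipotent, and $p$ is invertible in the ground field. So its first $\vp$-cohomology is trivial, and every fixed point of $Y_\mu$ lies in $L(U^\sigma)\cdot t^\mu$. The orbits $Y_\nu$ partition $\Gr_G$ and $\sigma Y_\nu=Y_{\sigma\nu}$. Hence there are no other fixed points.
\end{proof}

\subsection{The functor}\label{functor} Let $i:\Gr_H\to\Gr_G$ be the inclusion, and let $\Sat_G^\vp$ be the category of $\vp$-equivariant objects of $\Sat_G$. Put $\ep=d_G-d_H$, a locally constant function $\Gr_H\to\mathbb Z/2$. Define
\[
\Phi\cF=\ptH^{\ep}(i^*\cF),\qquad\cF\in\Sat_G^\vp.
\]
The complex $i^*\cF$ is $L^+H\times\vp$-equivariant. Each Schubert cell of $H$ lies in a Schubert cell of $G$, so $i^*\cF$ is ULA. By Lemma \ref{basic}, $\Phi\cF$ belongs to $\Sat_H$, and $\Phi$ commutes with base change in $S$.

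\begin{Prop}\label{weights}
For $\mu\in X_*(T_H)$ there are natural isomorphisms
\[
\omega_\mu(\Phi\cF)\cong\tH^0\big(R\Gamma_c(Y^H_\mu,\cF)[\la2\rho_G,\mu\ra]\big)\cong\tH^0(\omega_\mu\cF).
\]
Consequently $\omega(\Phi\cF)\cong\tH^0(\omega\cF)$.
\end{Prop}

\begin{proof}
Take $n$ large with $n\equiv\ep(\mu)$. Applying \eqref{texact} for $H$ gives
\[
\omega_\mu(\Phi\cF)=\rH^{\,n+\la2\rho_H,\mu\ra}\big(\vp,R\Gamma_c(Y_\mu^H,\cF)\big).
\]
The degree on the right has the parity of $\la2\rho_G,\mu\ra$, which gives the first isomorphism. By Lemmas \ref{loc} and \ref{fixed}, the restriction map
\begin{equation}\label{res}
\omega_\mu\cF=R\Gamma_c(Y_\mu,\cF)[\la2\rho_G,\mu\ra]\longrightarrow R\Gamma_c(Y^H_\mu,\cF)[\la2\rho_G,\mu\ra]
\end{equation}
has perfect cone. This gives the second isomorphism. For the last claim, note that the spaces $\omega_\nu\cF$ with $\sigma\nu\ne\nu$ sum to a free module.
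\end{proof}

\subsection{External products} Let $\mathcal P\subset\Sat^\vp_G$ be the full subcategory of objects $\cF$ for which $\omega\cF$ is a permutation module. It contains the unit and is closed under convolution. We also write $\Phi$ for the functor attached to $G^r$ with the diagonal action of $\vp$, whose fixed group has identity component $H^r$.

\begin{Lem}\label{kunneth}
For $\cF_1,\dots,\cF_r\in\mathcal P$, the map
\[
\kappa:\Phi\cF_1\boxtimes\cdots\boxtimes\Phi\cF_r\longrightarrow\Phi(\cF_1\boxtimes\cdots\boxtimes\cF_r)
\]
given by \eqref{cup} is an isomorphism.
\end{Lem}

\begin{proof}
Since $\omega$ is exact and faithful, it suffices to check this on each weight space $\omega_{(\mu_1,\dots,\mu_r)}$. The maps \eqref{res} commute with the K\"unneth isomorphisms. So under Proposition \ref{weights}, $\kappa$ becomes, up to sign, the cup product
\[
\textstyle\bigotimes_j\tH^0(\omega_{\mu_j}\cF_j)\longrightarrow\tH^0\big(\bigotimes_j\omega_{\mu_j}\cF_j\big).
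\]
Each $\omega_{\mu_j}\cF_j$ is a summand of a permutation module, and Lemma \ref{perm}(1) applies.
\end{proof}

\subsection{Fusion} The function $\ep$ extends to a locally constant function on $\Gr_{H,r}$, equal away from the diagonals to the sum of its values on the factors. For a $\vp$-equivariant complex $\cK$ on $\Gr_{G,r}$, put
\[
\Phi_r(\cK)=\ptH^\ep(\cK|_{\Gr_{H,r}}),
\]
where perversity is now taken relative to $X^r$. Restriction to a closed subscheme need not preserve the ULA property, so the next lemma requires an argument.

\begin{Lem}\label{ula}
For $\cF_1,\dots,\cF_r\in\Sat_G^\vp$, the perverse sheaf $\Phi_r(\cF_1\circledast\cdots\circledast\cF_r)$ is ULA over $X^r$.
\end{Lem}

\begin{proof}
Each geometric fibre of $\widetilde\Gr_{G,r}\to X^r$ is $\vp$-equivariantly isomorphic to $\Gr_G^r$, via the partial convolution maps. By Lemma \ref{fixed}, $\vp$ acts freely on the complement of $\widetilde\Gr_{H,r}$. On $\widetilde\Gr_{H,r}$, the twisted product of the $\cF_j$ restricts to the twisted product of the $i^*\cF_j$.

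Apply Lemma \ref{loc} to $W=m^{-1}(\Gr_{H,r})$ and $W'=\widetilde\Gr_{H,r}$. Together with proper base change, it gives
\[
\Phi_r(\cF_1\circledast\cdots\circledast\cF_r)\cong\ptH^\ep(i^*\cF_1\circledast\cdots\circledast i^*\cF_r).
\]
The fusion product on the right is ULA. We conclude by Lemma \ref{basic}.
\end{proof}

The following theorem and Proposition \ref{weights} together prove Theorem \ref{tensorintro}.

\begin{Thm}\label{tensor}
The functor $\Phi:\mathcal P\to\Sat_H$ has a symmetric monoidal structure, compatible with base change in $S$.
\end{Thm}

\begin{proof}
Let $\cF_1,\dots,\cF_r\in\mathcal P$. By Lemma \ref{ula} and (P2), the isomorphism $\kappa$ of Lemma \ref{kunneth} extends uniquely across the diagonals to an isomorphism
\[
\kappa_r:\Phi\cF_1\circledast\cdots\circledast\Phi\cF_r\xrightarrow{\ \sim\ }\Phi_r(\cF_1\circledast\cdots\circledast\cF_r).
\]
The functor $\Phi_r$ commutes with base change. So $\kappa_2$ restricts on the diagonal to a natural isomorphism
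\[
\beta:\Phi\cF_1*\Phi\cF_2\xrightarrow{\ \sim\ }\Phi(\cF_1*\cF_2).
\]
The functor $\Phi$ takes the unit to the unit, compatibly with $\beta$.

For associativity, consider $\kappa_3$ over the open set where $x_3\neq x_1,x_2$. There it is the composite of $\kappa_2\boxtimes\mathrm{id}$ with a cup product, because the two maps agree away from $x_1=x_2$. Applying (P2) over the plane $x_1=x_2$, we find that on this plane $\kappa_3$ restricts to $\kappa_2\circ(\beta\circledast\mathrm{id})$. Its restriction to the small diagonal is therefore $\beta\circ(\beta*\mathrm{id})$. The same argument with the plane $x_2=x_3$ identifies this restriction with $\beta\circ(\mathrm{id}*\beta)$.

It remains to treat commutativity. Consider summands of $\Phi\cF_1$ and $\Phi\cF_2$ on which $(d_H,\ep)$ takes the constant values $(d_1,\ep_1)$ and $(d_2,\ep_2)$. Away from the diagonal, $\kappa_2$ commutes with the interchange of factors up to $(-1)^{\ep_1\ep_2}$. By (P2) the same holds on the diagonal. Now include the signs in the two commutativity constraints. The total discrepancy is $-1$ raised to the power
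\[
\ep_1\ep_2+(d_1+\ep_1)(d_2+\ep_2)+d_1d_2\equiv\ep_1d_2+\ep_2d_1\pmod2.
\]
Replace $\beta$ by $(-1)^{\ep_1d_2}\beta$. This sign is bimultiplicative, so associativity is preserved, and it cancels the discrepancy.

All of these constructions commute with base change in $S$.
\end{proof}

\section{The dual homomorphism}\label{dual}

\subsection{The norm} The group $\vp$ acts on $\Sat_G$ by symmetric monoidal functors. For $V\in\Sat_G$ set
\[
\Nm V=V*\sigma V*\cdots*\sigma^{p-1}V.
\]
Cyclic permutation of the factors, using the commutativity constraint, makes $\Nm V$ a $\vp$-equivariant object. This defines a symmetric monoidal functor $\Nm:\Sat_G\to\Sat_G^\vp$, which is not additive. We have $\omega(\Nm V)=(\omega V)^{\otimes p}$ with the cyclic action, so $\Nm V\in\mathcal P$. Put $\Psi=\Phi\circ\Nm$.

\begin{Thm}\label{psi}
There is a homomorphism $\psi:{}^cH\to{}^cG$ over $\Pi$, defined over $\Fp$, such that $\Psi\cong\psi^*$ as tensor functors. Its formation commutes with base change in $S$, up to conjugation by $\check G(\Fp)$. Its restriction to $\check H$ has finite kernel.
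\end{Thm}

\begin{proof}
By Proposition \ref{weights} and Lemma \ref{perm}(2), there are natural isomorphisms
\begin{equation}\label{fibre}
\omega(\Psi V)\cong\tH^0\big((\omega V)^{\otimes p}\big)\cong\omega V.
\end{equation}
The functor $\omega$ on $\Sat_H$ is linear, exact and faithful. Hence $\Psi$ is linear, exact and faithful. It is symmetric monoidal by Theorem \ref{tensor}. On local systems supported on the unit section, Lemma \ref{perm}(2) identifies $\Psi$ with the identity, as a tensor functor.

Thus $\omega$ and $\omega\circ\Psi$ are two fibre functors on $\Rep({}^cG)$, with a given identification on $\Rep(\Pi)$. The tensor isomorphisms between them which extend this identification form a $\check G$-torsor over $\Fp$. By Lang's theorem this torsor has a rational point. A choice of point gives $\psi$ by Tannakian duality, and another choice conjugates $\psi$ by an element of $\check G(\Fp)$.

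Let $S'\to S$ be a base change, with fundamental group $\Pi'$. The group $\check G\rtimes\Pi'$ is the fibre product ${}^cG\times_\Pi\Pi'$. So a homomorphism into it over $\Pi'$ is determined by its composite to ${}^cG$. The claim about base change now follows from the same property of $\Psi$.

Finally, \eqref{fibre} carries the weight $\nu$ of $V$ to the weight $\sum_j\sigma^j\nu$ of $\Psi V$. These sums include all of $pX_*(T_H)$. Hence the kernel of $\psi|_{\check H}$ meets a maximal torus in a finite subgroup scheme. Being normal, the kernel is finite.
\end{proof}

\subsection{Relation to the Brauer homomorphism} Now let $S=\Spec\mathbb F_q$. The $\sigma$-stable Borel subgroup $B$ need not be defined over $\mathbb F_q$, so Frobenius need not act on the source of \eqref{res}. This is the reason for the form of Lemma \ref{trace}.

\begin{Thm}\label{brauer}
For every $V\in\Sat_G$ we have $f_{\Psi V}=\br(f_V)$.
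\end{Thm}

\begin{proof}
Choose a Borel pair $T_H\subset B_H$ of $H$ defined over $\mathbb F_q$. Over the algebraic closure, extend it to a $\sigma$-stable Borel pair of $G$. It suffices to compare the constant terms of the two functions along $B_H$. Fix $\mu\in X_*(T_H)^\phi$ and set
\[
C=R\Gamma_c(Y^H_\mu,\Nm V)[\la2\rho_G,\mu\ra].
\]
This is a complex of $\Fp[\vp]$-modules on which $\phi$ acts.

The function $\br(f_V)$ is the restriction of $f_{\Nm V}$ to $\Gr_H(\mathbb F_q)$. The trace formula with $\Fp$-coefficients \cite{De} gives
\[
\mathrm{CT}(\br f_V)(\mu)=\tr(\phi,C),\qquad\mathrm{CT}(f_{\Psi V})(\mu)=\tr(\phi,\omega_\mu\Psi V).
\]
The first isomorphism of Proposition \ref{weights} is $\omega_\mu\Psi V\cong\tH^0(C)$. Its construction uses only $Y_\mu^H$ and the class $u$, so it commutes with $\phi$.

The map \eqref{res} goes from the permutation module $\omega_\mu(\Nm V)$ to $C$ and has perfect cone. By Lemma \ref{trace}, $\tr(\phi,C)=\tr(\phi,\tH^0(C))$. The two constant terms therefore agree.
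\end{proof}

\subsection{Number fields} We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Spread $G$, $\sigma$ and $H$ out over an open subscheme $S\subset\Spec\mathcal O_F[1/p]$. Take $\psi$ from Theorem \ref{psi} and pull it back to $\Gal(\overline F/F)$.

Let $v$ be a closed point of $S$, with residue field $\mathbb F_q$. The algebra $\cH_{G,v}$ and the algebra $\cH_G$ of the fibre at $v$ both have Cartan bases $(c_\lambda)$, indexed by the Frobenius-invariant dominant coweights. Matching these bases gives an isomorphism of algebras compatible with the Satake isomorphisms. Indeed, Macdonald's formula \cite{Mac} for the Satake transform of $c_\lambda$ involves only $q$ and the root datum with its Frobenius action. The same holds for $H$.

In both algebras, $\sigma$ sends $c_\lambda$ to $c_{\sigma\lambda}$. In both, the restriction of $c_\lambda$ to $H$ is $\sum c_\mu$, where $\mu$ runs over the invariant dominant coweights of $H$ which are $G$-conjugate to $\lambda$. So $\br_v$ is identified with $\br$.

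By Theorem \ref{brauer} and the base change statement of Theorem \ref{psi}, $\br$ takes the character of $V$ to the character of $\psi^*V$, for every representation $V$ of the group ${}^cG$ of the fibre at $v$. These characters span the Hecke algebra, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lgroup}]
If $p=2$, then $\chi$ is trivial, so ${}^cG={}^LG$ and ${}^cH={}^LH$.

Suppose that $p$ is odd. Whenever $\rho_G$ is a character of $T$, the map $g\gamma\mapsto g\rho_G(\chi(\gamma))\gamma$ is an isomorphism ${}^cG\to{}^LG$. It carries our Satake isomorphism to the classical one, normalized by the square root of the modulus character which $\rho_G$ defines. This applies to $G$, which is simply connected. It remains to see that $\rho_H$ is a character of $T_H$.

Let $\mathfrak g=\bigoplus_{j\in\mathbb Z/p}\mathfrak g_j$ be the decomposition into eigenspaces of $\sigma$. The $H$-modules $\mathfrak g_j$ and $\mathfrak g_{-j}$ are dual. For $j\ne0$, they together contribute to $2\rho_G|_{T_H}$ the sum of the positive weights of $\mathfrak g_j$ minus the sum of its negative weights. Modulo $2X^*(T_H)$ this is $\det\mathfrak g_j$, which is trivial because $H$ is semisimple. Since $p$ is odd, the nonzero $j$ fall into such pairs. Hence $2\rho_H\equiv2\rho_G|_{T_H}\equiv0$ modulo $2X^*(T_H)$.
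\end{proof}

\subsection{Inner automorphisms} When $\sigma$ is inner, the norm can be omitted. The following is a uniform version, valid also for non-split groups, of the homomorphisms found in \cite{Tr}.

\begin{Prop}
Suppose that $\sigma$ is conjugation by an element $s\in G(S)$ of order $p$. Then there is a homomorphism $\iota:{}^cH\to{}^cG$ over $\Pi$ such that $\iota^*V$ and $V$ have the same weight multiplicities for every $V\in\Rep({}^cG)$.
\end{Prop}

\begin{proof}
Here $T_H=T$. The action of $s\in L^+G$ makes every object of $\Sat_G$ equivariant for $\vp$, compatibly with fusion. The resulting action on cohomology is trivial because $G$ is connected. So we obtain a tensor functor $\Sat_G\to\mathcal P$. By Proposition \ref{weights}, its composite with $\Phi$ preserves every weight space. The proof of Theorem \ref{psi} now applies to this composite.
\end{proof}

For example, the subgroup $\mathrm{Sp}_{2a}\times\mathrm{Sp}_{2b}\subset\mathrm{Sp}_{2a+2b}$ gives a homomorphism $\mathrm{SO}_{2a+1}\times\mathrm{SO}_{2b+1}\to\mathrm{SO}_{2a+2b+1}$ in characteristic $2$. It has no counterpart in characteristic $0$.

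\begin{thebibliography}{JMW}
\bibitem[AS]{AS} P. Achar and P. Sobaje, \emph{Steinberg quotients and Smith--Treumann localization}, arXiv:2606.21697.
\bibitem[De]{De} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.
\bibitem[DM]{DM} F. Digne and J. Michel, \emph{Groupes r\'eductifs non connexes}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).
\bibitem[F1]{F1} T. Feng, \emph{Smith theory and cyclic base change functoriality}, with an appendix by T. Feng and G. Lonergan, Forum Math. Pi 12 (2024).
\bibitem[F2]{F2} T. Feng, \emph{Modular functoriality in the local Langlands correspondence}, arXiv:2312.12542.
\bibitem[HS]{HS} D. Hansen and P. Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023).
\bibitem[JMW]{JMW} D. Juteau, C. Mautner and G. Williamson, \emph{Parity sheaves and tilting modules}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
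\bibitem[LL]{LL} S. Leslie and G. Lonergan, \emph{Parity sheaves and Smith theory}, arXiv:1708.08174.
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Inst. 2, 1971.
\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem[RW]{RW} S. Riche and G. Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. IH\'ES 136 (2022).
\bibitem[St]{St} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).
\bibitem[Tr]{Tr} D. Treumann, \emph{Smith theory and geometric Hecke algebras}, Math. Ann. 375 (2019).
\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).
\bibitem[Z1]{Z1} X. Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, IAS/Park City Math. Ser. 24, 2017.
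\bibitem[Z2]{Z2} X. Zhu, \emph{A note on integral Satake isomorphisms}, arXiv:2005.13056.
\end{thebibliography}

\end{document}
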